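# Topological invariance of the multiplicity and of the reduction of singularities of plane holomorphic foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topologically equivalent germs of singular holomorphic foliations in $(\mathbb C^2,0)$ have isomorphic reductions of singularities and the same algebraic multiplicity. This answers a question of J.-F. Mattei, and removes the generalized curve hypothesis from the equisingularity theorem of Camacho, Lins Neto and Sad. We also show that the divergent formal separatrices, up to equisingularity, are topological invariants.

## 1. Introduction

Let $\mathcal F$ be the germ of foliation defined by a holomorphic vector field $X$ with an isolated zero at $0\in\mathbb C^2$. Its *multiplicity* $\nu(\mathcal F)$ is the order of $X$ at $0$. A *topological equivalence* is a germ of homeomorphism of $(\mathbb C^2,0)$ sending leaves to leaves. It sends convergent separatrices to convergent separatrices [CLS].

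In the minimal reduction of $\mathcal F$ all singularities are reduced, and the dicritical (non-invariant) components of the divisor are pairwise disjoint and everywhere transverse to the foliation. A saddle-node of *order* $k$ (Milnor number $k+1$) has a convergent strong separatrix and a possibly divergent weak one. It is *tangent* if its weak separatrix lies in the divisor. For a component $D$ of the divisor, let $k(D)$ be the sum of the orders of the saddle-nodes whose weak separatrix lies in $D$. The foliation is a *generalized curve* if its reduction has no saddle-node, and *of second type* if it has no tangent one.

Classification theorems for degenerate germs, such as [G1] and those surveyed in [MMS], usually assume that the foliation is a generalized curve. The convergent separatrices then determine the reduction. Without this assumption, the first two questions of a topological classification were open (see [MoR, §1] and [CRS, Conjecture 1]). Is the reduction a topological invariant? Is the multiplicity one, as Mattei asked? The best previous results are these.

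- Both are invariants of generalized curves (Camacho–Lins Neto–Sad [CLS]).
- Both are invariants of second type foliations whose formal separatrices all converge ([GM], [MoR, §3]). Câmara–Reis–Sampaio [CRS] obtain the invariance of $\nu$ when hypotheses of this kind are made on only one of the two foliations, or at a singular point of the first blow-up.
- The multiplicity is preserved by differentiable and by bi-Lipschitz equivalences (Rosas [R1, R2]).
- $C^\infty$ equivalences preserve the formal separatrices up to equisingularity, and hence the reduction of second type foliations (Mol–Rosas [MoR]).

We answer both questions with no hypothesis on the foliations or on the homeomorphism.

**Theorem.** *Let $h$ be a topological equivalence between singular germs $\mathcal F$ and $\mathcal F'$. There is an isomorphism $D\mapsto D'$ between the dual trees of their minimal reductions, preserving self-intersections and dicritical components, such that:*

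1. *$k(D)=k(D')$ for every $D$.*
2. *The map $S\mapsto h(S)$ extends to a bijection between all formal separatrices, sending those attached to $D$ to those attached to $D'$. It sends the weak separatrix of a non-tangent saddle-node to that of a non-tangent saddle-node of the same order.*
3. *$\nu(\mathcal F)=\nu(\mathcal F')$.*

In particular, being of second type is a topological property.

**Outline.** In a nodal sector of a saddle-node, the leaves contain rays tending to the origin, parametrized by a first integral $c$. In the universal cover of a leaf, the endpoint of such a ray is approached from both sides by paths that leave a fixed ball. When $c$ turns around $\infty$, these paths are shifted as by a parabolic transformation. We show that no other end of a leaf behaves in this way, essentially because a tree has no parabolic automorphisms (§5). So $h$ preserves nodal sectors (§6). Circles of nodal rays sweep out cones over knots, and these knots supply the information that the convergent separatrices lack (§§7–8).

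The decomposition into blocks in §3 is in the spirit of the work of Marín and Mattei (see [MMS]). Lemma 3.1 is a variant of known proofs of the separatrix theorem [CS, T]. Lemma 2.1 is a local case of known continuity results for the leafwise Poincaré metric (see [LN]).

## 2. Leaves in a ball

Write $|z|$ for the norm in $\mathbb C^2$ and $B_\varepsilon$ for the open ball. Let $U=B_r$ be small and put $U^*=U\setminus\{0\}$. For $p\in U^*$ let $u_p:\mathbb D\to U^*$ be the universal covering of the leaf of $\mathcal F|_{U^*}$ through $p$, with $u_p(0)=p$ and $u_p'(0)\in\mathbb R_{>0}X(p)$. We call it *the disc of $p$*, and read functions and subsets of $U$ in $\mathbb D$ through $u_p$. By the maximum principle, the components of $u_p^{-1}(B_\varepsilon)$ are simply connected.

**Lemma 2.1.** *The map $(p,\zeta)\mapsto u_p(\zeta)$ is continuous.*

*Proof.* Let $p_n\to p$, and let $v$ be a limit of a subsequence of $u_{p_n}$. By the maximum principle $v(\mathbb D)\subset U$.

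Write $u_p'=g\,X(u_p)$. On any smaller disc, the solution of $w'=gX(w)$, $w(0)=p_n$, exists for large $n$ and tends to $u_p$. It factors through $u_{p_n}$. In the limit, $u_p=v\circ\psi$ with $\psi:(\mathbb D,0)\to(\mathbb D,0)$. So $v$ is not constant.

Write $u_{p_n}'=g_nX(u_{p_n})$. The $g_n$ converge off the discrete set $v^{-1}(0)$, hence everywhere, and $v'=g_\infty X(v)$. By uniqueness of solutions, $v$ omits $0$ and lies in the leaf of $p$. Thus $v=u_p\circ\chi$ with $\chi(0)=0$ and $\chi\circ\psi=\mathrm{id}$. The Schwarz lemma and the normalization give $\chi=\mathrm{id}$. ∎

Consequently, continuous families of leafwise paths have continuous families of lifts.

We use Koebe's lemma in the following form, a standard consequence of the two-constants theorem: *if $g:\mathbb D\to\mathbb C^m$ is holomorphic, $|g|\le M$ and $|g(0)|\ge a>0$, then a path on which $|g|\le\varepsilon$ has Euclidean diameter at most $d(\varepsilon,a,M)$, where $d\to0$ as $\varepsilon\to0$.* It has two consequences.

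**(K1)** If a leafwise path tends to $0$ or to a point of $\partial U$, each of its lifts *lands*, that is, converges to a point of $\partial\mathbb D$. The landing point is continuous in families of paths that extend continuously to their limit points.

**(K2)** If $|z-z_0|$ is small along a path from $a\in\mathbb D$ to $\zeta\in\partial\mathbb D$, it is uniformly small along the geodesic from $a$ to $\zeta$. Indeed, after moving a point of this geodesic to $0$, the path has diameter at least $1$. In particular, paths with different limits in $\overline U$ land at different points.

A *ray* is a leafwise path $[0,\infty)\to U^*$ tending to $0$. Two rays are *equivalent* if they have lifts to one disc that land at the same point $\zeta$. In that case, join the two lifts into a path with both ends at $\zeta$, and draw the geodesic from each of its points to $\zeta$. By (K2), this exhibits the two rays as the sides of a *strip*: a leafwise map $[0,1]\times[0,\infty)\to U^*$ tending to $0$ at infinity. The construction is continuous in parameters.

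Conversely, the sides of a strip are equivalent by Koebe's lemma. So equivalence does not depend on $U$ and is preserved by topological equivalences.

## 3. Walls and hairs

### 3.1. Local models

A *hole* of an invariant component $D$ is a singular point of the foliation on $D$, or an intersection with a dicritical component. We need the following fact.

**(M)** *In the minimal reduction, an invariant $(-1)$-curve $D$ containing no weak separatrix has at least three holes.*

Otherwise, contract $D$. The multiplicity at the resulting point is the number of singular points on $D$ minus one. So this point is regular, or has a linear part with distinct eigenvalues. Their ratio is not in $\mathbb Q_{>0}$, since the singularities on $D$ are reduced. If a dicritical component passes through the point, the point is regular and the component is transverse to the leaf. We still have a reduction, contradicting minimality.

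We work with the minimal reduction followed by one blow-up at each saddle-node whose strong separatrix is not in the divisor. If $\mathcal F$ is already reduced, we blow up once. Near a point of the divisor, $|z|$ is comparable to the modulus of a monomial.

**Non-degenerate points** have an equation
$$d\log x+\kappa\,(1+xy\,a(x,y))\,d\log y=0 .$$
The Camacho–Sad index of $\{y=0\}$ is $-1/\kappa$. If $\kappa$ is real and negative, the point is a *node*, and we can take $a=0$. Otherwise we call it a *saddle*. A saddle with periodic holonomy is linearizable [MM].

**Saddle-nodes** are described by [HKM, MR] as follows. There are coordinates with strong separatrix $\{x=0\}$, constants $A\neq0$ and $\beta$, and a variable $t=Ax^{-k}$ with the properties below. Call *sector* each of the $k$ regions $|\arg t|\le\pi$. Its *axis* is $\arg t=0$ and its *edges* are $\arg t=\pm\pi$.

- For each sector $\sigma$ there are holomorphic coordinates $(x,Y^\pm)$ on $-\pi/4\le\pm\arg t\le5\pi/4$, with $Y^\pm=y+O(x)$, such that $C^\pm=Y^\pm e^tt^\beta$ are first integrals.
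- Near the axis, $C^+-C^-$ is a constant $\tau_\sigma$. So $c=C^+=C^-+\tau_\sigma$ is a first integral on $\sigma$.
- Along the upper edge of $\sigma$, the function $C^-$ of the next sector is obtained from $C^+$ by a germ of biholomorphism fixing $0$.
- The weak separatrix converges if and only if all $\tau_\sigma$ vanish. In that case we take it to be $\{y=0\}$. Then $Y^\pm/y=1+O(x)$, and $d\log y/dt=-1+O(1/t)$ along leaves.

We call the saddle-node *convergent* or *divergent* accordingly.

To *rotate* a point of a sector is to follow its leaf over $|t|=\mathrm{const}$ to the axis. This increases $|Y^\pm|$, hence $|z|$, by at most a bounded factor. It follows that two leafwise paths in one sector, close to the origin and with the same endpoints, are leafwise homotopic close to the origin.

### 3.2. Pieces

Around each hole take a small bidisc, called a *box*, and rescale it to $\{|x|,|y|\le1\}$. For a saddle-node, arrange that $x=1$ is on an edge. The boxes are taken small enough for the finitely many estimates below.

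If $\{y=0\}$ is an invariant component of the divisor, we call $\{|x|=1\}$ a *wall*, and its points with $x=1$ *markers*. The same applies with $x$ and $y$ exchanged. Thus every saddle-node has a *strong wall* $\{|y|=1\}$, and a tangent one also has a *weak wall* $\{|x|=1\}$. For a convergent non-tangent saddle-node we add the weak wall $\{|y|=e^{-|t|^2}\}$, with markers where $x>0$.

Let $Z=\{f=0\}$ be a finite union of convergent separatrices containing all those attached to invariant components. For $U$ small, the walls are disjoint closed hypersurfaces of $\overline U\setminus\{0\}$, transverse to the leaves and disjoint from $Z$. They cut $U^*$ into *pieces*, whose adjacency graph is a tree:

- a *block* for each invariant component $D$, lying over $D$ minus the boxes;
- boxes of saddles at corners of the divisor;
- *exit boxes*, namely the boxes of the other saddles and the regions $|y|\le e^{-|t|^2}$ just added;
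- saddle-node boxes, with these regions removed;
- boxes of nodes;
- neighbourhoods of dicritical components, including their boxes.

In a disc, the components of the walls form a locally finite family of disjoint simple *curves*. They cut the disc into *plaques*, whose adjacency graph is again a tree. Along a curve near the origin, $|z|$ changes by a bounded factor between consecutive markers.

### 3.3. Routes

A *route* is a finite succession of the following moves, each starting across the wall where the previous one ended:

- cross a block from one wall to another;
- in a block with at least three holes, go around exactly one other hole and return to the same wall;
- cross a corner saddle box;
- cross a saddle-node box from the weak wall to the strong wall;
- as the obligatory last move, cross an exit box to $\partial U$.

A side of a wall is *open* if some route starts into it.

**Lemma 3.1.** *From every block there is a route to a saddle exit box that visits no piece twice and has the following property. Give weight $\lambda=1$ to the first block and to each block entered through a saddle-node, and divide the weight by $\kappa$ on crossing a saddle box entered through $|x|=1$. Then all weights, including the one after the exit box, have positive real part.*

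*Proof.* Start from $D_0$ with weight $1$. To a hole $p$ of a component $D$ of weight $\lambda_D$, give weight $\lambda_p=-\mathrm{CS}(D,p)\lambda_D$. Let $\mathcal A$ be the set of components reached through non-degenerate corners with all weights of positive real part. These corners are saddles.

Suppose that no component in $\mathcal A$ contains a weak separatrix, or a non-corner saddle with $\operatorname{Re}\lambda_p>0$. Then $\operatorname{Re}\lambda_p\le0$ at every hole that does not join two components of $\mathcal A$. The index formula [CS] reads $\lambda_DD^2+\sum_p\lambda_p=0$. So $V=\sum_{\mathcal A}(\operatorname{Re}\lambda_D)D$ satisfies $V\cdot D\ge0$ for all $D\in\mathcal A$. This contradicts the negative definiteness of the intersection form.

Hence we reach an exit box or a weak wall. In the second case, cross the saddle-node and start again. We cannot cross it back, so the process ends. ∎

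A side of a wall is *dead* if it consists of a chain of corner saddle boxes and two-hole blocks, ending in a one-hole block. A dead side is not open. A hole is dead if the box side of its wall is dead.

The holonomy around a dead hole has finite order, by induction along the chain and [MM]. By (M), the components of the chain have self-intersection at most $-2$. The index formula then puts the index at the hole in $(-1,0)$. So this order is at least $2$.

**Lemma 3.2.** *(a) The inner side of a compact curve in a disc is dead.*

*(b) In a block with at least three holes, consider a loop based on the wall of a non-dead hole and going around exactly one other hole. Its lifts to a disc join distinct curves.*

*Proof.* (a) We use induction on the number of curves enclosed. The plaque $P$ just inside the given curve $C$ is compact.

The local models show that exit boxes, node boxes, saddle-node boxes and dicritical pieces have no compact plaques. For saddle-nodes, note that the strong holonomy has no small periodic orbit, and that a plaque containing a closed curve of the weak wall reaches the strong wall along an edge.

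If $P$ lies in a corner saddle box, it meets the other wall, and induction applies.

Suppose $P$ lies in a block with $v$ holes. It is a planar covering of the base, of some degree $n$. By induction, all holes other than that of $C$ are dead. By Lemma 3.1 the hole of $C$ is then not dead, so $C$ is the only boundary curve over it. Each other hole carries at most $n/2$ boundary curves. Hence
$$n(2-v)=\chi(P)\ge 1-(v-1)n/2 .$$
This forces $v\le2$, so the inner side of $C$ is dead.

(b) Let $\gamma_1,\dots,\gamma_{v-1}$ be standard loops around the other holes, with $\gamma_1$ the given one. Let $G$ be the free product of the cyclic groups they generate, where $\gamma_i$ has the order of its holonomy if its hole is dead, and infinite order otherwise.

The fundamental group of a plaque is normally generated by its compact boundary curves. By (a) it maps trivially to $G$. If the lift joined a curve to itself, $\gamma_1$ would be a power of $\gamma_1\cdots\gamma_{v-1}$ in $G$. This is false, because $v\ge3$ and all factors are non-trivial. ∎

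### 3.4. Hairs

Fix a route for each open side, and a route as in Lemma 3.1 for each block. We lift them to leafwise paths starting at markers close to the origin.

In a block, we lift a fixed path between the markers. In an added exit box, we follow the leaf radially outwards in $x$. In any other box, entered at a marker with $y=e^w$, we follow the leaf over the segment
$$\log y=(1-s)w,\qquad 0\le s\le1 .$$
Here the branch $w$ is taken within bounded distance of a fixed half-line $\mathbb R_+\theta$. We require $\operatorname{Re}\theta<0$ and, for a saddle, $\operatorname{Re}\kappa\theta<0$. Such a $\theta$ exists because $\kappa$ is not real negative.

At a saddle, $|y|$ increases, $|x|$ decreases, and $|xy|\le e^{-\mathrm{const}|w|}$. The path ends at $(e^{w'},1)$ with $w'=\kappa w+o(1)$. In an exit box it first leaves $U$, close to the separatrix and transversally to $\partial U$.

At a saddle-node, $t$ starts on the negative real axis and $dt/ds=w(1+O(1/t))$. So the path stays in $\operatorname{Re}t<0$ and ends at a marker of the strong wall with $t\sim w$.

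The resulting path, stopped at $\partial U$, is a *hair*, and its initial marker is its *root*. Hairs are defined for all roots in some $B_\delta$. They have the following properties.

- **(H1)** In a disc, a hair meets at most $N$ curves, with $N$ fixed. It never returns to the curve of its root. Indeed, by Lemma 3.2(b) it does not backtrack in the tree of plaques.
- **(H2)** As the root tends to $0$, the maximum of $|f|$ on the hair tends to $0$. For roots with $|z|\ge\varepsilon$, hairs have bounded length and $|f|$ is bounded below on them.
- **(H3)** For each $\varepsilon$ there is $\eta$ such that, if a point of a hair lies in $B_\eta$, the part of the hair before it lies in $B_\varepsilon$. Indeed the root is close to $0$ by (H2), so all moves but the last are too. In the last move $|z|$ is increasing up to a bounded factor.

For the routes of Lemma 3.1 we take $\theta=-1/\lambda$. No change of branch is then needed along the way. So these hairs depend continuously on the logarithm of the coordinate of the root, as long as its imaginary part stays bounded.

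### 3.5. Barriers

A wall is *rigid* if both its sides are open. Its curves are non-compact by Lemma 3.2(a). We call them *rigid lines*.

**Lemma 3.3.** *For each small $\varepsilon$ there is $\eta$ with the following property. If a path $\alpha$ in a disc lies in $B_\eta$ and joins two points of a rigid line, then the arc of the line between them lies in $B_\varepsilon$. If moreover $\alpha$ projects into a compact set $K\subset B_\eta\setminus Z$, this arc stays within Poincaré distance $C(K)$ of $\alpha$.*

*Proof.* Take a marker in $B_\delta$ interior to the arc. Its two hairs form a proper path that crosses the line exactly once. So $\alpha$ meets one of them. By (H3) the marker is close to $0$. Since $|z|$ changes by a bounded factor between markers, the arc cannot leave $B_\varepsilon$.

If the hair meets $K$, its root is bounded away from $0$ by (H2). The part of the hair up to the meeting point then has bounded length and lies in a fixed compact subset of $U^*$. So it has bounded Poincaré length. ∎

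In each block with $v\ge3$ holes, choose a hole whose box side is open (Lemma 3.1). Its wall is rigid. Choose $v-2$ disjoint arcs in the base, with endpoints on the boundary circle of this hole, cutting the base into annuli that each contain one other boundary circle. Their lifts to a disc that lie in $B_\delta$ are called *gates*.

A *barrier* is either a rigid line, or a gate together with the rigid lines through its endpoints. A barrier has two *sides*. For a gate, these are the two components of the complement of the barrier adjacent to the interior of the gate. Points behind its lines are on neither side.

**Lemma 3.4 (persistence).** *There is $\eta>0$ with the following property. Let $b_1(s),\dots,b_m(s)$ be points moving continuously in a continuous family of discs of leaves not contained in $Z$, with $s$ in an interval. Suppose that they avoid walls and blocks, and are joined in the disc by paths lying in $B_\eta$. Fix a partition of the indices into two non-empty sets. Then the number of barriers of either kind having these two sets on their two sides is finite and independent of $s$.*

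*Proof.* Fix $s_0$. Join the $b_i(s_0)$ by a compact connected graph $\Gamma$ lying in $B_\eta$ and transverse to the walls. For $s$ near $s_0$, the points where $\Gamma$ meets rigid walls move continuously.

If two of these points are on the same line at $s_0$, they remain so nearby. Conversely, suppose they are on the same line for a sequence $s_n\to s_0$. By Lemma 3.3 the arcs between them stay in a compact subset of $\mathbb D$. By Lemma 2.1 a limit of these arcs joins them inside the wall at $s_0$. So the lines meeting $\Gamma$ persist and separate the same points of $\Gamma$. This proves the lemma for lines.

For gates, add to $\Gamma$ all arcs of rigid lines between two of its points. The resulting compact set $\Gamma_s^+$ varies continuously and is close to the origin. If a gate barrier has points $b_i$ on both sides, its gate meets $\Gamma_s^+$. To see this, replace the excursions of a path of $\Gamma$ behind the lines of the barrier by arcs of those lines.

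So only the deformations of the finitely many gates meeting $\Gamma^+_{s_0}$ matter. For each of them, enlarge $\Gamma$ by paths close to the origin that cross its lines next to its endpoints, and that join it, within its sides, to the $b_i(s_0)$ lying on these sides. Apply the first part to the enlarged graph. Each $b_i(s)$ keeps its position: on one side, on the other, or behind a line. ∎

## 4. Nodal rays

For a sector $\sigma$, put $E_\sigma=\mathbb C$ if the saddle-node is divergent and $E_\sigma=\mathbb C^*$ otherwise. For $c\in E_\sigma$, the *nodal ray* $\gamma_c=\gamma_{\sigma,c}$ is the part $t\ge T$ of the axis on which the first integral equals $c$. Here $T$ is large, and can be fixed for $c$ in a compact set. No nodal ray lies in a convergent separatrix.

At a divergent saddle-node, the rays with $c\in\{0,\tau_\sigma\}$ are called *special*. The graph $Y^+=0$ continues over $0\le\arg t\le2\pi$. It joins $\gamma_{\sigma,0}$ to the ray $c=\tau_{\tilde\sigma}$ of the next sector $\tilde\sigma$. If $\tau_{\tilde\sigma}=0$, it continues further. A maximal union of such graphs is a *fan*. A fan is swept out by equivalent radial rays, and its two end rays lie in sectors with $\tau\ne0$.

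For $t$ large in $\sigma$, let $m(t)=(x(t),1)$ be the marker of the strong wall. The *escape path* $J(t)$ comes from the origin along the axis as far as $|t|$. It then follows the rotation arc backwards to $m(t)$, and ends with the continuous hair from $m(t)$. This hair does not return to the box. The path $J(t)$ is continuous in $t$, and
$$\max_{J(t)}|f|\to0\qquad\text{as }|t|\to\infty .$$

We have $\log C^\pm(m(t))=t+\beta\log t+o(1)$. Hence the equation $c(m(t))=c$ has the following solutions $t_n(c)$, which depend continuously on $c$ along paths.

- If $c\ne0$, there are solutions $t_n$ for $n\gg0$, with $t_n\sim2\pi in$.
- If $c\ne\tau_\sigma$, there are solutions $t_n$ for $n\ll0$, with $t_n\sim2\pi in$.
- If $|c|$ is large, $t_n$ is defined for all $n\in\mathbb Z$, and $\min_n|t_n|$ is large. One positive turn of $c$ around a large circle carries $t_n$ to $t_{n+1}$.

A lift of $\gamma_c$, landing at $\zeta$, determines lifts of the $J(t_n)$. Let $e_n\neq\zeta$ be their other landing points. They tend to $\zeta$, by Koebe's lemma applied to $f$.

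**Lemma 4.1.** *If $\gamma_c$ is not special, $e_n$ tends to $\zeta$ from the counterclockwise side as $n\to+\infty$, and from the other side as $n\to-\infty$.*

*Proof.* Fix a large $n_0$. For $m,n\gg n_0$, let $\Pi_{m,n}$ be the path from $\partial U$ to $\partial U$ formed by $J(t_{-m})$ and $J(t_n)$ without their common tail. It is close to $Z$, so it misses the rotation arc and the hair of $J(t_{n_0})$. It therefore meets $J(t_{n_0})$ only along one segment of the axis, where it crosses from right to left. So $e_{-m}$ and $e_n$ lie in the two corresponding arcs between $e_{n_0}$ and $\zeta$. ∎

**Lemma 4.2.** *Two distinct lifts of nodal rays land at the same point if and only if they lie in one lifted fan.*

*Proof.* Suppose both land at $\zeta$. Form $\Pi_{n,n}$ for the first one. If it is special, use the lower escape paths of the first ray of its fan and the upper ones of the last, and join them across the fan at large $|t|$.

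As above, the lift of $\Pi_{n,n}$ shrinks to $\zeta$ and has its endpoints on opposite sides of $\zeta$. So the second ray meets it at a late time. Hairs cross saddle-node boxes only where $\operatorname{Re}t<0$, so the meeting point is not on a hair. It therefore lies on the first ray or on a nodal ray of its fan. The converse is clear. ∎

**Lemma 4.3.** *Let $\rho_s$ be a continuous family of rays, with $s$ in a manifold. Suppose a lift of $\rho_{s_0}$ lands at the same point as a lift of a non-special ray $\gamma_{c_0}$. Continue these lifts to nearby leaves, obtaining $\rho_s$ and $\gamma_{c(s)}$. Then they land at the same point for all $s$ near $s_0$.*

Here and below, continuous families of rays tend to $0$ locally uniformly in the parameter.

*Proof.* On a fixed connected neighbourhood of $s_0$, all $e_n(s)$ with $|n|$ large are defined and continuous. By (K2), the landing point of $\rho_s$ never equals one of them. So it remains between $e_{-n}(s)$ and $e_n(s)$. Let $n\to\infty$ and apply Lemma 4.1. ∎

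## 5. Nodal rays are topological

**Proposition 5.1.** *If $\gamma_{c_0}$ is a non-special nodal ray of $\mathcal F$, then $h(\gamma_{c_0})$ is equivalent to a nodal ray of $\mathcal F'$.*

*Proof.* Make the constructions of §3 for $\mathcal F'$, with $Z'=\{f'=0\}\supset h(Z)$ and $\overline{U'}\subset h(U)$. In this proof, walls, hairs and barriers are those of $\mathcal F'$, while escape paths are those of $\mathcal F$.

On $J(t)$ mark the point of the exit box where $|y|=\varepsilon_0$, with $\varepsilon_0$ small and fixed. Stop $h(J(t))$ when it first reaches $\partial U'$. For $|t|\ge R$, with $R$ large, the part before the marked point lies in the ball $B_\eta$ of Lemma 3.4. The rest is close to a compact subset of $Z'\setminus\{0\}$, so it avoids walls and blocks.

Choose a path $c(s)$ of non-special values, for $-1\le s\le1$. It starts at $c(-1)=c_0$, and on $[0,1]$ it goes once around a circle so large that all $|t_n|\ge R$. Work in the disc of the initial point of $h(\gamma_{c(s)})$, and let $\zeta$ be the landing point of this ray. Let $J_n$ be the lift of $h(J(t_n))$, let $b_n(s)$ be its marked point, and let $e_n$ now denote its outer landing point. These are defined for all $n$ if $s\ge0$, and for $|n|\ge n_0$ if $s<0$.

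For $s=-1$ and $s=0$, we have $\max_{J_n}|f'|\to0$, so $J_n$ shrinks to $\zeta$. The single crossing in the proof of Lemma 4.1 is preserved by $h$. So $e_n$ and $e_{-n}$ tend to $\zeta$ from opposite sides.

Also $b_n(1)=b_{n+1}(0)$. Lemma 3.4 therefore gives, at $s=0$:

**(T)** *If a barrier splits a finite set of points $b_n$ between its two sides, every translate of this splitting is realized by a barrier of the same kind.*

We use repeatedly that paths landing at four distinct points of $\partial\mathbb D$, taken in cyclic order, cannot lie alternately on the two sides of a line.

**Step 1. At $s=0$, each rigid line has all but finitely many $b_n$ on one side.**

A line gives a sequence of signs, recording the side of each $b_n$. The part of $J_n$ from $b_n$ to $e_n$ misses the line. So the sequence is eventually constant in each direction.

Only finitely many lines separate $b_0$ from $b_1$. By (T), there is $L_0$ such that any two sign changes of any line are at most $L_0$ apart.

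Suppose a line $W_0$ has sign $-$ near $-\infty$ and sign $+$ near $+\infty$. By (T) there are lines $W_j$, $j\in\mathbb Z$, whose sequences are its translates by $j(L_0+2)$. The line $W_0$ lies on the $-$ side of $W_j$ for $j>0$, because it separates two points of that side. Likewise it lies on the $+$ side of $W_j$ for $j<0$.

For large $n$, the line $W_0$ meets $J_{-n}\cup J_n$. On a wall, $f'\to0$ implies $z\to0$. So $W_0$ has markers tending to $\zeta$ with $z\to0$. By (H2), Koebe's lemma and (K2), their hairs land at points that tend to $\zeta$ and differ from $\zeta$.

Suppose infinitely many of them land on the side of the $e_n$ with $n>0$. Then one of these hairs lands between two points $e_n$ whose signs are $+$ for each of $W_1,\dots,W_{N+1}$. It starts on the $-$ side of these lines, so it must meet all of them. This contradicts (H1). The other case is symmetric.

**Step 2. If the conclusion of Step 1 holds at $s\in\{-1,0\}$, no rigid line contains a sequence tending to $\zeta$ with $z\to0$.**

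Otherwise, take the hairs at nearby markers, on the side containing only finitely many $b_n$. They land at points tending to $\zeta$ and different from it. These points alternate with the $e_n$, which is impossible.

It follows that each barrier misses $J_n$ for large $|n|$. It also misses the tail of any ray landing at $\zeta$, and the tails of the strips between such rays. All these sets lie in one component of its complement.

**Step 3. There is $L$ such that, at $s=0$ and at $s=-1$, no barrier has on each of its sides two points $b_i,b_j$ with $|i-j|>L$.**

By Lemma 3.4 it suffices to treat $s=0$. For lines, any $L\ge L_0$ works, by Step 1.

Suppose a gate barrier has, on each side, two indices differing by more than $L_0$. Then at most $L_0+1$ points $b_n$ lie behind each of its lines. So it has points $b_i,b_j$ on opposite sides with $0<j-i\le2L_0+3$.

Only finitely many gate barriers have $b_0$ and one of $b_1,\dots,b_{2L_0+3}$ on opposite sides. By Step 2, each of them has a side containing finitely many $b_n$. Take $L\ge L_0$ larger than the diameters of these finite sets of indices. Then (T) gives the claim.

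From now on $s=-1$. Step 3 shows that Step 2 applies. Let $\rho$ be the lift of $h(\gamma_{c_0})$. We modify it freely among rays landing at $\zeta$, and may take it piecewise smooth and in general position.

**Step 4. We may assume that $\rho$ meets no rigid line and no gate.**

Fix a compact path through $\rho(0)$, $b_{n_0}$ and $b_{n_0+L+1}$. By Steps 2 and 3, any barrier with $\rho(0)$ on one side and the tail of $\rho$ on the other meets this path.

So only finitely many rigid lines separate $\rho(0)$ from the tail. Let $Q$ be the complementary region of the rigid lines just beyond the last of them, or the region containing $\rho(0)$ if there is none. The ray returns to $Q$ after every excursion. Replace each late excursion by an arc of the line it crosses. By Lemma 3.3 we still have a ray, and it still lands at $\zeta$. Push it slightly into $Q$ and discard an initial segment.

The gates met by this ray are disjoint compact cross-cuts of $Q$. Suppose infinitely many of them separate its initial point from its tail. They tend to $\zeta$ with $z\to0$. Their barriers meet a fixed compact path, so infinitely many are attached to one rigid line. This contradicts Step 2. We can therefore remove the excursions across gates in the same way, since $|z|$ varies by a bounded factor along a gate.

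**Step 5. Descent to a saddle-node.**

Cut the blocks with at least three holes along the chosen arcs, and regard the resulting annular parts as pieces. By Lemma 3.1 every wall has an open side. Orient each non-rigid wall from its open side to the other, and count it as part of the piece into which it points.

Among the pieces visited by $\rho$ at arbitrarily late times, choose one, $P$, that cannot be reached from another by an oriented path. At late times, $\rho$ can enter or leave $P$ only through an outgoing wall. There are four cases.

*(a) $P$ is a two-hole block, an annular part of a block, a corner saddle box or an exit box.*

Then $P$ has at most one outgoing wall, and it has a wall that is outgoing or rigid. For a piece with two walls, this holds because the inner side of one is open exactly when the outer side of the other is. For an annular part we mean its uncut wall; the inner side of that wall, like that of the wall of an exit box, is open.

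Choose the outgoing wall if there is one, and a rigid one otherwise. Off $Z'$, the piece retracts along the leaves onto this wall, and the retraction preserves convergence to $0$:

- in a block, lift a retraction of the annulus;
- in a saddle box, use a real flow that increases one of $|x|,|y|$ and decreases the other;
- in an added exit box, move radially in $x$.

If the wall is rigid, we obtain a ray in a rigid line, contradicting Step 2. Otherwise we obtain an equivalent ray that avoids $P$.

*(b) $P$ is a convergent saddle-node box.*

If $\rho$ eventually stays in one sector of $P$, rotation shows that it is equivalent to a nodal ray, and we are done.

Otherwise each late passage through a sector has an endpoint on an edge or on the weak wall. There $c$ is small, because the point is close to the origin. So $c\to0$ along the passages.

Send each point of these passages to the point of the weak wall with the same $c$ and the same $\arg t$. The two points are joined, close to the origin, by two rotations and a segment of the axis. On an edge this path is homotopic to the radial one, so the construction agrees on adjacent sectors. This pushes $\rho$ out of $P$ onto the weak wall, which is rigid or outgoing. We conclude as in (a).

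*(c) $P$ is a divergent saddle-node box.*

Then $\rho$ eventually stays in $P$. If it stays in one sector, we are done as before.

It cannot cross a sector with $\tau\ne0$ from edge to edge at a late time, since $C^+$ and $C^-$ would both be small. So the continuous determination of $\arg t$ along $\rho$ is bounded. In the remaining case, $\rho$ thus returns at arbitrarily late times to one edge, with one value of $\arg t$.

An excursion into a sector that returns to the same edge is homotopic to a radial segment. By induction, the same holds for the path between two of these returns. So the value of the first integral $C^+$ at the returns is constant. It tends to $0$, so it is $0$. Hence $\rho$ is equivalent to a radial ray of a fan, and so to a nodal ray.

*(d) $P$ is a one-hole block, a dicritical piece or a node box.*

These have no outgoing wall, so $\rho$ eventually stays in $P$. In a one-hole block the plaques are compact, which is impossible. In a dicritical piece, $\rho$ lies in a convergent separatrix. Then so do the tails of $h(\gamma_{c_0})$ and $\gamma_{c_0}$, which is false.

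In a node box, $|x||y|^\kappa$ is a non-zero constant on the plaque of $\rho$. So, on this plaque, $f'$ is small only near the node. A path starting on the tail of $\rho$, along which $f'$ is small enough, therefore stays close to the origin. But for large $n$ such paths reach $b_n$, where $|z|$ is bounded below. This is a contradiction.

Each push in (a) or (b) decreases the number of pieces reachable by oriented paths from the pieces visited at late times. So the process ends with a nodal ray. ∎

## 6. The correspondence between sectors

**Proposition 6.1.** *There are a bijection $\sigma\mapsto\sigma'$ between the sectors of $\mathcal F$ and those of $\mathcal F'$, and homeomorphisms $\varphi:E_\sigma\to E_{\sigma'}$, such that $h(\gamma_c)$ is equivalent to $\gamma'_{\varphi(c)}$ for every $c$. The lifts with a common landing point can be chosen continuously in $c$.*

*Proof.* Apply Proposition 5.1 to $h$ and $h^{-1}$, and use Lemma 4.2. After removing finitely many points from $\bigsqcup E_\sigma$ and $\bigsqcup E_{\sigma'}$, equivalence defines a bijection $\varphi$ between non-special values. For a given lift of $h(\gamma_c)$, the lift of $\gamma'_{\varphi(c)}$ with the same landing point is unique. By Lemma 4.3 it is continuous in $c$, and $\varphi$ is a homeomorphism. So $\varphi$ matches the sectors and extends to homeomorphisms of Riemann spheres.

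Let $c_0\in E_\sigma$ be a removed point. Let $\Delta$ be a small disc around it and $\Delta^*=\Delta\setminus\{c_0\}$. Put $c_*=\varphi(c_0)$, and let $a(c)$ be the initial point of $h(\gamma_c)$. Then $|f'(a(c))|$ is bounded below on $\Delta$.

Let $\zeta(c)$ be the landing point of $h(\gamma_c)$, and let $\xi(c)$ be the other end of the geodesic from $\zeta(c)$ through $a(c)$. In the disc of $a(c)$ these two points are antipodal. By Koebe's lemma there is $\varepsilon>0$ such that
$$\text{no path on which }|f'|\le\varepsilon\text{ joins }\zeta(c)\text{ to }\xi(c).\tag{$*$}$$
In this proof, escape paths are those of $\mathcal F'$, with $|t|$ so large that $|f'|\le\varepsilon$ on them. Order $\partial\mathbb D\setminus\{\xi(c)\}$ counterclockwise.

*The value $c_*$ lies in $E_{\sigma'}$.* If $\sigma'$ is convergent, $f'$ has non-zero winding number along circles around $0$ in $E_{\sigma'}$. It has winding number zero along $a(\partial\Delta)$. So $c_*\ne0,\infty$.

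Suppose $\sigma'$ is divergent and $c_*=\infty$. Let $\varphi(c)$ turn around a large circle. By $(*)$, the position of $e_n$ relative to $\zeta$ in our order does not change, while $e_n$ becomes $e_{n+1}$. So this position is independent of $n$. This contradicts Lemma 4.1.

*The point $\xi(c)$ stays away from $\zeta(c)$.* We now work in the disc of the initial point of $\gamma'_{\varphi(c)}$. Let $\gamma^1,\dots,\gamma^l$ be the nodal rays of the fan of $\gamma'_{c_*}$, by increasing $\arg t$. If $c_*$ is not special, $l=1$. For the hairs, use a branch of $\log x$ that is continuous across the fan.

These rays deform to nodal rays landing at points $\zeta_1(c),\dots,\zeta_l(c)$. For $c\in\Delta^*$ they are non-special, the $\zeta_i(c)$ are distinct, and one of them is $\zeta(c)$. For $\Delta$ small, their tails are joined by paths with $|f'|\le\varepsilon$. So $\xi(c)$ differs from all $\zeta_i(c)$ and from the landing points of their escape paths.

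Take a marker $m(t)$ far out on the edge between the sectors of $\gamma^i$ and $\gamma^{i+1}$. It corresponds to some $c\in\Delta^*$. Let its hair land at $e$. As $C^+(m(t))$ turns repeatedly around a small circle centred at $0$, the point $t$ stays large and passes through $t_n$ for all large $n$. By Lemma 4.1 and continuity, $e>\zeta_i$. Symmetrically, $e<\zeta_{i+1}$. Hence $\zeta_1<\dots<\zeta_l$ throughout $\Delta^*$.

For a fixed large $n$, the escape path $J(t_n)$ of $\gamma^l$ and the escape path $J(t_{-n})$ of $\gamma^1$ are defined on all of $\Delta$. Let $e^+$ and $e^-$ be their landing points. For $n$ large we have
$$e^-<\zeta_1\le\zeta\le\zeta_l<e^+$$
at one point of $\Delta^*$, hence on all of $\Delta^*$. The points $e^\pm$ and $\zeta$ extend continuously to $c_0$, with $e^\pm\ne\zeta$. So $\xi(c)$ stays away from $\zeta(c)$ as $c\to c_0$.

*Conclusion.* The geodesic from $\xi(c)$ to $\zeta(c)$ thus has a point $g(c)$ in a fixed compact subset of $\mathbb D$. Both families of rays tend to $0$ uniformly. By (K2), if $a(c)$ were far ahead of $g(c)$ on this geodesic, $|z|$ would be small at $a(c)$. If it were far behind, $|z|$ would be small at $g(c)$. Both are false, so $a(c)$ stays in a compact set.

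The cluster set of $a(c)$ at $c_0$ is connected and lies in a discrete fibre. So $a(c)$ extends continuously to $c_0$. By (K1), the two rays at $c_0$ land at the same point. The same argument for $h^{-1}$ shows that $\varphi(E_\sigma)=E_{\sigma'}$. ∎

This correspondence respects the types of saddle-nodes. Consider the loop of initial points of the $\gamma_c$, as $c$ describes a circle around $0$. It has non-zero linking number:

- with every convergent separatrix, in the tangent case;
- with the weak separatrix only, in the convergent non-tangent case;
- with no convergent separatrix, in the divergent case.

Lemma 3.1 provides a convergent separatrix other than the weak one. So $h$ preserves the three cases. In the second case it preserves the weak separatrix and the number of sectors attached to it.

By Lemma 4.2, the special rays are the nodal rays equivalent to another nodal ray. So $\varphi$ preserves them, and their grouping into fans. The end rays of fans are those in sectors with two special values, so they are preserved too. The fans join the sectors of a divergent saddle-node into one cycle. Hence $h$ induces a bijection between divergent saddle-nodes, preserving their orders.

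## 7. From rays to links

We call *cone* a set of either of the following kinds.

- For a sector of a tangent saddle-node: the union of the $\gamma_c$, for $c$ on a Jordan curve around $0$.
- For a divergent saddle-node: the union of its fans and, in each sector with $\tau_\sigma\ne0$, of the $\gamma_c$ for $c$ on a simple arc from $\tau_\sigma$ to $0$.

A cone is the image of an injective family of rays $S^1\times[0,\infty)\to U^*$. For $T$ large, $|z|$ is strictly decreasing along each ray. We use at most one cone for each divergent saddle-node. A *curvette* of $D$ is a branch whose strict transform is smooth and meets $D$ transversally, away from the corners.

**Lemma 7.1.** *A finite union of disjoint cones and convergent separatrices is ambiently homeomorphic, as a germ, to the following curve. Keep the separatrices. Replace the cones of the first kind by distinct generic curvettes of the component containing the weak separatrix. Replace each cone of the second kind by a curvette through its saddle-node.*

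*Proof.* We use homeomorphisms supported in the saddle-node boxes.

For the second kind, choose a compactly supported continuous real function $g(c)$ that increases strictly along the arc. Shift $\arg t$ by a small multiple of $g(c)$, cut off away from the axis, keeping $|t|$ and $c$ fixed. The cone becomes a graph $y=\phi(x)$ with $\phi\to0$. Move it to $y=0$ inside each disc $x=\mathrm{const}$.

For the first kind, a compactly supported isotopy of $\mathbb C^*$, cut off in the same way, makes the Jordan curves round. Since $Y^+/y=1+O(x)$, a radial adjustment makes the cones invariant under rotation of $y$. Modulo this rotation, each small level set of $|xy|$ in the box is an annulus, which each cone meets in one interior point. Isotopy extension in these annuli moves the points to distinct fixed values of $x$. ∎

Let $K_1$ be a finite disjoint union of cones of $\mathcal F'$. By §6, $\varphi^{-1}$ defines corresponding cones of $\mathcal F$. Let $K_0$ be their image under $h$. Parametrize $K_0$ and $K_1$ by families of rays $k_0(\theta)$ and $k_1(\theta)$ over the same union of circles, so that $\varphi$ is respected and fans correspond to the same intervals.

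There are lifts of $k_0(\theta)$ and $k_1(\theta)$ with a common landing point, continuous in $\theta$. Outside the fans this is Proposition 6.1. It extends over the fans by Lemma 4.2. So, by §2, the two rays are the sides of a continuous family of strips.

**Proposition 7.2.** *Let $\Sigma$ be a finite, possibly empty, union of convergent separatrices of $\mathcal F'$. The complements of $K_0\cup\Sigma\cup\{0\}$ and $K_1\cup\Sigma\cup\{0\}$ have isomorphic local fundamental groups at $0$.*

*Proof.* Call a round ball a neighbourhood *of type 1*, and the image under $h$ of a round ball a neighbourhood *of type 0*. We only use small ones, which miss the initial segments of the strips.

In a disc, the components of such a neighbourhood are simply connected. For type 0 this follows from the maximum principle for $\mathcal F$. A ray $k_j(\theta)$ meets a neighbourhood of type $j$ in a terminal interval. So its lifts give proper lines in these components. We treat a lifted fan as a single thick line. Distinct lines then land at distinct points, by Lemma 4.2.

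*Matching points.* In a disc, index the lifted strips by $i$. Strip $i$ has sides $k_0^i$ and $k_1^i$, landing at $\zeta_i$. Let $w_i$ be the winding number mod $2$ of its boundary, closed up at $\zeta_i$. It vanishes off the strip.

For a path $\alpha$ near the origin, from $p\notin K_0$ to $q\notin K_1$, put
$$\epsilon_i(p,q)=\alpha\cdot k_1^i+w_i(p)=\alpha\cdot k_0^i+w_i(q)\pmod 2 .$$
This does not change when $p$ crosses $k_1^i$ or $q$ crosses $k_0^i$, so it is defined for all such $p,q$. It depends only on the endpoints in the disc. It is locally constant in families, and hence constant along a fan. It vanishes unless strip $i$ meets $\alpha$.

Fix $V_1$ of type 1. For $p\notin K_0\cup\Sigma$ close to $0$, let $\Omega$ be the component of $V_1$ containing $p$ in the disc of $p$. Say that $q\in\Omega\setminus K_1$ *matches* $p$ if $\epsilon_i(p,q)=0$ for all $i$.

Matching is an open condition on $(p,q)$. Indeed the strips tend to $0$ uniformly, so a sequence of lifted strips meeting a convergent sequence of compact paths has a convergent subsequence.

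For each line $k_1^i$ in $\Omega$, the condition $\epsilon_i=0$ defines one of its sides, $P_i$. So the matching points form one component of $\Omega\setminus K_1$, if there are any. Such a component is simply connected.

*Matching points exist.* Choose neighbourhoods $V\subset V'\subset V_0\subset V_1$, with $V$ round and $V_0$ of type 0. Choose them so that a strip meeting $V$ stays in $V'$ from that level on, and a strip meeting $V'$ stays in $V_0$ from that level on. For $p\in V$, let $O\subset O'\subset O_0$ be their components containing $p$. Then $\epsilon_i$ vanishes identically for every $i$ such that $k_1^i$ misses $\Omega$.

If strips $i$ and $j$ meet $O'$, then $P_i\cap P_j\ne\emptyset$. Otherwise $\epsilon_i(p,q)=1$ for $q$ far along $k_1^j$. The tail of strip $j$ misses strip $i$, since $\zeta_i\neq\zeta_j$. So the second formula for $\epsilon_i$ shows that $k_0^i$ separates $p$ from $k_0^j$ in $O_0$. Symmetrically, $k_0^j$ separates $p$ from $k_0^i$. This is impossible for two disjoint lines.

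Take $q_0\in O\setminus K_1$. If $q_0\notin P_i$, strip $i$ meets a fixed path from $p$ to $q_0$ in $O$. So this happens for finitely many lines. If it never happens, $q_0$ matches $p$.

Otherwise choose such an $i$ with $P_i$ minimal under inclusion. Take $q\in P_i\cap O'$ just next to line $i$. Suppose $q\notin P_j$ for some $j$. Then strip $j$ meets $O'$, and either $P_j\subsetneq P_i$ or $P_j\cap P_i=\emptyset$. Both have been excluded. So $q$ matches $p$.

*Maps between the complements.* The matching pairs form an open subset of $(V\setminus(K_0\cup\Sigma\cup\{0\}))\times\mathbb D$ with contractible fibres. Its projection is a microfibration, and a microfibration with weakly contractible fibres is a Serre fibration [W, Lemma 2.2]. So it has a section, unique up to homotopy. Evaluating $u_p$ on the section gives a map
$$\Phi:V\setminus(K_0\cup\Sigma\cup\{0\})\to V_1\setminus(K_1\cup\Sigma\cup\{0\}).$$
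Exchanging the types gives a map $\Psi$ in the other direction, with values in a prescribed neighbourhood $\widetilde V$ of type 0. We choose $V_1$ inside the neighbourhood on which $\Psi$ is defined.

Let $\alpha$ join $p$ to $q=\Phi(p)$, and let $\alpha'$ join $q$ to $\Psi(q)$. Then $\alpha\cdot k_0^i=w_i(q)=\alpha'\cdot k_0^i$. So $\alpha\alpha'$ ends in the component of $u_p^{-1}(\widetilde V\setminus K_0)$ where it starts. These components again form an open family with contractible fibres. Hence $\Psi\Phi$ is homotopic to the inclusion. The same holds with the roles exchanged.

By Lemma 7.1, both local fundamental groups are link groups. We have shown that each is a retract of the other. Link groups are finitely generated and residually finite [He], hence Hopfian. So the two groups are isomorphic. ∎

## 8. Proof of the theorem

Let $M\ge3$ exceed the number of formal separatrices attached to invariant components, for both foliations. Choose a finite set of convergent separatrices of $\mathcal F$ such that it, and its image under $h$, contain all convergent separatrices attached to invariant components and at least $M$ on each dicritical component.

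Add all divergent separatrices of $\mathcal F$. For each sector of each tangent saddle-node, add three generic curvettes of the component containing the weak separatrix. Call the resulting formal curve $\mathcal C$, and define $\mathcal C'$ likewise for $\mathcal F'$.

By §6, the branches of $\mathcal C$ and $\mathcal C'$ are in bijection. A divergent separatrix may be replaced by a curvette through the same point without changing the equisingularity class. By Lemma 7.1 and Proposition 7.2, corresponding sublinks of $\mathcal C$ and $\mathcal C'$ have isomorphic groups.

The group of a knot determines its Alexander polynomial, which determines the characteristic exponents of a branch [L]. For a two-component link with group $G$ and linking number $\ell$, the lower central quotient $G_2/G_3$ is $\mathbb Z/\ell$ [Mi]. So corresponding branches have the same characteristic exponents and the same pairwise intersection numbers. Hence $\mathcal C$ and $\mathcal C'$ are equisingular, and their minimal embedded resolutions have isomorphic trees, compatibly with the bijection of branches [Wa].

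The minimal embedded resolution of $\mathcal C$ is the minimal reduction of $\mathcal F$. Indeed, in the minimal reduction the total transform of $\mathcal C$ has normal crossings, and each $(-1)$-curve meets at least three other components of it. This holds by construction for dicritical components and for those containing a weak separatrix, and by (M) for the others. If $\mathcal F$ is reduced, both resolutions are trivial. The same applies to $\mathcal F'$, and this gives the isomorphism $D\mapsto D'$.

The dicritical components are those carrying at least $M$ of the chosen convergent separatrices, so they are preserved. The component $D$ carries exactly $3k(D)$ added curvettes, which proves (1). Any further convergent separatrix can be included in $\mathcal C$. Together with the end of §6, this proves (2).

For (3), if $\mathcal F$ is reduced then so is $\mathcal F'$, and both multiplicities equal $1$. Otherwise let $m(D)$ be the multiplicity of a curvette of $D$, which is determined by the weighted tree. Let $s(D)$ be the number of formal separatrices attached to $D$, and $v(D)$ the number of other components of the divisor meeting $D$. The multiplicity formula of [G2] (see also [MoR, §3]) reads
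$$\nu(\mathcal F)+1=\sum_{D\text{ invariant}}m(D)\bigl(s(D)+k(D)\bigr)+\sum_{D\text{ dicritical}}m(D)\bigl(2-v(D)\bigr).$$
Every term on the right is the same for $\mathcal F$ and $\mathcal F'$. Hence $\nu(\mathcal F)=\nu(\mathcal F')$. ∎
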